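\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cJ}{\mathcal J}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{A fluctuation--dissipation theorem for hyperbolic attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ruelle predicted that the susceptibility of a dissipative hyperbolic system has ``stable'' poles that are absent from the correlation functions of its SRB measure. He asked for examples in which the two kinds of poles separate as one leaves equilibrium.
We show that a mixing hyperbolic attractor of a $C^\infty$ diffeomorphism has no such poles, provided that none of its local stable slices lies in a smooth hypersurface of the stable manifold.
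Under this condition (i) every response function equals a correlation function of smooth observables, up to an error decaying at any prescribed exponential rate, and (ii) every Ruelle--Pollicott resonance appears in the power spectrum of a generic observable.
The condition is necessary and sufficient for the weighted form of (i). It holds on an open and dense set of attractors, and always for Anosov maps and for attractors with one-dimensional stable bundle.
\end{abstract}

\maketitle

\section{Introduction}

The SRB measure $\mu$ of a hyperbolic attractor $\Lambda$ of a smooth diffeomorphism $f$ depends differentiably on $f$ \cite{Ru97}.
A small kick along a vector field $X$ changes the expectation of an observable $A$, $n$ steps later, at the rate $\int X(A\circ f^n)\,d\mu$. The generating function of these numbers is the susceptibility.
In equilibrium, that is, when $\mu$ is a smooth volume, an integration by parts turns this response into a correlation function $\int (A\circ f^n)B\,d\mu$. This is the fluctuation--dissipation theorem.

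For a dissipative system $\mu$ is singular, and one can integrate by parts only along unstable manifolds.
Ruelle \cite{Ru98,Ru09} therefore split the susceptibility into an unstable part, which is a correlation series, and a stable part, which describes relaxation towards the attractor. He predicted that the stable part contributes poles that spontaneous fluctuations do not show.
In \cite[Section 3]{Ru09} he asks, for diffeomorphisms, for ``examples where the `stable' resonances separate from the `unstable' resonances as one moves away from equilibrium''.

We show that this separation can occur only in an exceptional geometric situation.
Call $\Lambda$ degenerate if, near some point, its intersection with a local stable manifold lies in a smooth hypersurface of that manifold.
If $\Lambda$ is nondegenerate, then for every $X$ and all $\theta,\epsilon>0$ we find a smooth function $B$ such that
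\[
\Big|\int X(A\circ f^n)\,d\mu-\int (A\circ f^n)\,B\,d\mu\Big|\le \epsilon\,\theta^n\|A\|_{C^r}
\qquad\mbox{for all $A$ and all $n\ge0$,}
\]
with $r$ independent of $\epsilon$. Every pole of the susceptibility is then a pole of a correlation series.
The same estimate holds for observables weighted along the orbit, and in that form it characterises nondegeneracy.

A related question is whether the correlations of $\mu$ see the whole discrete spectrum of the transfer operator. For nondegenerate attractors we prove that they do, and that one generic observable suffices.
We also prove that nondegeneracy can be tested at a single periodic point, and that it is open and dense in the $C^\infty$ topology.
It always holds for transitive Anosov maps, so no uniformly hyperbolic deformation of an equilibrium system gives the example Ruelle asked for.
A degenerate attractor can have a true stable pole, and we end with an example of this.

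Resonances are the discrete eigenvalues of transfer operators on anisotropic spaces \cite{BKL,BT07,GL,FRS}.
That the poles of SRB correlation series are among them is shown in \cite[Proposition 2.6]{Li}, \cite[Theorem 3]{FRS} and \cite[Theorem 1.2]{GL}.
The closest earlier work is that of Gou\"ezel and Liverani \cite{GL}, who study the restrictions of eigendistributions to the invariant leaves of $\Lambda$ and use them to describe correlations. Full support of resonant states is proved for Anosov systems in \cite{We}, and of coresonant states for expanding maps in \cite{Je}; see also \cite{LP} for restrictions to unstable leaves.
Leafwise information of this kind goes a long way when the leaves fill the manifold. For a proper attractor it is not enough, because the response differentiates across the leaves.
Our main step is to show that a distribution annihilated by $\mu$ also has vanishing transverse derivatives on $\Lambda$, unless $\Lambda$ is degenerate. The estimate above then follows from the usual duality between unique continuation and approximation.
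Conditions similar to degeneracy are studied for self-affine sets in \cite{FK}.

Resonant responses with no visible counterpart in the power spectrum have been reported numerically \cite{CS,GrL}; see \cite{CRV} for another point of view.
There is no conflict with our results, which give no bound on the size of $B$: a pole may be present with a very small residue.
We do not treat flows or maps of finite smoothness, and we do not claim that every degenerate attractor has a stable pole in its unweighted susceptibility.

Section \ref{sec:setup} fixes the setting and the function spaces, and Section \ref{sec:recap} recalls some spectral facts.
Section \ref{sec:null} proves the unique continuation result, Proposition \ref{dichotomy}.
Section \ref{sec:fdt} contains the main results, Theorems \ref{mainthm1} and \ref{mainthm2}.
Theorem \ref{mainthm3} in Section \ref{sec:generic} gives openness and density, and Section \ref{sec:examples} discusses examples.
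The function spaces are constructed in the Appendix.

\section{Response and correlations on a hyperbolic attractor}\label{sec:setup}

We make the following assumptions throughout.
\begin{enumerate}
\item[(A0)] $f$ is a $C^\infty$ diffeomorphism of a closed connected Riemannian manifold $M$ of dimension $d$.
\item[(A1)] $\Lambda=\bigcap_{n\ge0}f^n(U)$ for an open set $U$ with $f(\overline U)\subset U$. The set $\Lambda$ is hyperbolic, with splitting $E^u\oplus E^s$ of dimensions $d_u,d_s\ge1$, and $f|_\Lambda$ is topologically mixing.
\end{enumerate}
The neighbourhood $U$ may be taken as small as we wish. We use an adapted metric and fix $\tau<1$ strictly larger than $\|Df|_{E^s}\|$ and $\|Df^{-1}|_{E^u}\|$.
The SRB measure $\mu$ is mixing and has support $\Lambda$ \cite{Bo}. We write $\mu(A)=\int A\,d\mu$, and functions are complex-valued unless stated otherwise.

\begin{definition}
For smooth functions $A,B$ and a smooth vector field $X$, the susceptibility and the correlation series are
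\[
\Psi_{A,X}(\zeta)=\sum_{n\ge0}\zeta^n\mu\big(X(A\circ f^n)\big),\qquad
C_{A,B}(\zeta)=\sum_{n\ge0}\zeta^n\mu\big(B\cdot A\circ f^n\big).
\]
\end{definition}

\begin{definition}
The attractor is \emph{degenerate} if there are $z\in\Lambda$, a neighbourhood $W$ of $z$ in $W^s_{\rm loc}(z)$, and $s\in C^\infty(W,\mathbb R)$ such that $s=0$ on $\Lambda\cap W$ and $ds(z)\ne0$. Otherwise it is \emph{nondegenerate}.
\end{definition}

An \emph{adapted chart} at $z\in\Lambda$ is a system of smooth coordinates $(x,y)\in\mathbb R^{d_u}\times\mathbb R^{d_s}$, isometric on $E^u_z$ and on $E^s_z$, in which $W^u_{\rm loc}(z)=\{y=0\}$ and $W^s_{\rm loc}(z)=\{x=0\}$.
With each chart we choose a small $\eta>0$, and then open balls $D^u,D^s$ about the origin of the same small radius. We put
\[
Q=D^u\times D^s,\qquad \Omega=\{\omega\in 2D^s:(0,\omega)\in\Lambda\}.
\]
A smooth graph $y=\gamma(x)$, with $\gamma:D^u\to3D^s$, is \emph{admissible} if $\|D\gamma\|\le\eta$.

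The next proposition collects standard consequences of the stable manifold theorem, the inclination lemma and bounded distortion; see \cite{Bo,KH,PS} and \cite[Section 3.1]{GL}.
Part (III) is obtained by foliating the support of $h$ locally by discs in the unstable cone and cutting their images into pieces of fixed size.

\begin{proposition}\label{geometry}
\begin{enumerate}
\item[(I)] In an adapted chart, the unstable plaque through $(0,\omega)$, $\omega\in\Omega$, is an admissible graph $\gamma_\omega$. For continuous $A$ supported in $Q$,
\begin{equation}\label{disint}
\mu(A)=\int_\Omega\int A(x,\gamma_\omega(x))\,\rho_\omega(x)\,dx\,d\nu(\omega),
\end{equation}
where $\nu$ is a finite measure of full support on $\Omega$ and $\rho_\omega>0$. The maps $\omega\mapsto\gamma_\omega,\rho_\omega$ are bounded and continuous into $C^\infty$.
\item[(II)] The set $\Omega$ has no isolated points. For each periodic point $p\in\Lambda$, the $\omega$ with $(0,\omega)\in W^u(p)$ are dense in $\Omega$.
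\item[(III)] Let $h\in C_c^\infty(U)$. For all large $n$ one can write
\[
\int h\cdot A\circ f^n\,d{\rm vol}=\iint\phi_a(x)A(x,\gamma_a(x))\,dx\,d\varsigma_n(a),
\]
where $\varsigma_n$ is a measure on an index set, $\phi_a\in C_c^\infty(D^u)$, and the $\gamma_a$ are admissible graphs in finitely many fixed adapted charts.
Uniformly in $n$, the $\gamma_a$ are bounded in $C^\infty$, $\int\|\phi_a\|_{C^N}d\varsigma_n\le C_N$ for each $N$, and each $\gamma_a$ is within $C\tau^n$ in $C^0$ of a plaque $\gamma_{\omega(a)}$.
\end{enumerate}
\end{proposition}

For $g\in C^\infty(M)$ define the weighted operator $L_gA=g\cdot A\circ f$, so that
\[
L_g^nA=g\cdot(g\circ f)\cdots(g\circ f^{n-1})\cdot A\circ f^n .
\]
We use the Hilbert spaces of Faure, Roy and Sj\"ostrand \cite{FRS}. Since that paper treats Anosov maps, we prove the following statement in Appendix \ref{app}. Here $H^r$ is the usual Sobolev space, and the constants $C,N$ may depend on $r$.

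\begin{proposition}\label{spaces}
After shrinking $U$ and increasing $\tau<1$, there are Hilbert spaces $\cH_r$, $r\in\mathbb N$, with these properties.
\begin{enumerate}
\item[(I)] $H^r\subset\cH_r\subset H^{-r}$ continuously, $C^\infty(M)$ is dense in $\cH_r$, and $\|bv\|\le C\|b\|_{C^N}\|v\|$ for smooth $b$.
\item[(II)] For $g\in C_c^\infty(U)$, the operator $L_g$ on $\cH_r$ is the sum of a compact operator and an operator of norm at most $C_0\|g\|_\infty\tau^r$, with $C_0$ independent of $r$ and $g$.
\item[(III)] Let $P$ be a differential operator of order at most $k$ with smooth coefficients, and let $r\ge k+d$. In an adapted chart,
\begin{equation}\label{trace}
\Big|\int\phi(x)\,(Pv)(x,\gamma(x))\,dx\Big|\le C\|\phi\|_{C^N}\|v\|_{\cH_r}
\end{equation}
for $v\in C^\infty(M)$ and $\phi\in C_c^\infty(D^u)$, uniformly over $C^\infty$-bounded families of admissible graphs $\gamma$.
\item[(IV)] In an adapted chart, $\delta(x)s(y)\in\cH_r$ whenever $s\in C_c^\infty(D^s)$ and $r\ge d$.
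\end{enumerate}
\end{proposition}

By density, the integral in \eqref{trace} extends to all $v\in\cH_r$. It defines a distribution on $D^u$, which we call the \emph{trace} of $Pv$ on $\gamma$. For fixed $v$ the integral is continuous in $(\phi,\gamma)$.
By \eqref{disint}, $v\mapsto\mu(Pv)$ also extends to a bounded functional on $\cH_r$.
Identities between such functionals, such as the chain rule, Taylor's formula and \eqref{disint}, pass from smooth $v$ to all of $\cH_r$. We use this freely.

Fix $g_0\in C_c^\infty(U,[0,1])$ equal to $1$ near $f(\overline U)$ and put $L=L_{g_0}$. Then $L^nA=g_0\cdot A\circ f^n$ for $n\ge1$.
By Proposition \ref{spaces}, $\sum\zeta^nL^n:C^\infty(M)\to\mathcal D'(M)$ extends meromorphically to $\mathbb C$. If $1/\lambda$ is a pole, $\lambda$ is called a \emph{resonance}, and we denote the order of the pole by $j(\lambda)$.
Equivalently, for all large $r$, $\lambda$ is an eigenvalue of $L$ on $\cH_r$ whose largest Jordan block has size $j(\lambda)$.
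The resonances are also the inverses of the zeros of the dynamical determinant \cite{BT08}.
All the series $\Psi_{A,X}$ and $C_{A,B}$ are meromorphic in $\mathbb C$, with poles only at the points $1/\lambda$ and of order at most $j(\lambda)$.

\section{Recap of quasi-compactness and Schr\"oder's equation}\label{sec:recap}

Let $T$ be a bounded operator on a Banach space, with essential spectral radius less than $\theta$. Let $\Pi$ be the finite-rank spectral projector for the eigenvalues of modulus at least $\theta$. Then
\begin{equation}\label{remainder}
\|T^n(I-\Pi)\|\le C\theta^n,
\end{equation}
and $\Pi$ maps any dense subspace onto its range.
A closed $T$-invariant subspace is preserved by the resolvent near infinity, and hence by analytic continuation on the unbounded component of the resolvent set. It is therefore preserved by $\Pi$ and by the projector of each of these eigenvalues.

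From now on we fix a periodic point $p\in\Lambda$ of least period $q$, put $F=f^q$, and take an adapted chart at $p$. Write
\[
F(x,0)=(F_u(x),0),\qquad F(0,y)=(0,F_s(y)).
\]
The box $Q$ is so small that $\|DF_s\|\le\tau$ on $\overline{D^s}$ and $\|DF_u^{-1}\|\le\tau$ on $\overline{D^u}$. An induction with the chain rule gives
\begin{equation}\label{iterates}
\|D^iF_s^n\|+\|D^iF_u^{-n}\|\le C_i\tau^n\qquad(i\ge1).
\end{equation}
Let $\kappa_1,\dots,\kappa_{d_s}$ be the eigenvalues of $DF_s(0)$, and write $\kappa^\alpha=\prod\kappa_i^{\alpha_i}$ for a multi-index $\alpha$.

\begin{definition}
A \emph{Schr\"oder function} at $p$, with multiplier $\kappa$, is a nonzero $\sigma\in C^\infty(W^s(p))$ such that $\sigma\circ F=\kappa\sigma$.
\end{definition}

Put $K\sigma=\sigma\circ F_s$. A smooth eigenfunction of $K$ on $\overline{D^s}$ with eigenvalue $\kappa\ne0$ extends uniquely to a Schr\"oder function by $\sigma=\kappa^{-n}\sigma\circ F^n$. If it vanishes on $\Omega\cap D^s$, the extension vanishes on $\Lambda\cap W^s(p)$.
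The following lemma is classical. We write ${\rm jet}_{k-1}\sigma$ for the Taylor polynomial of degree $k-1$ at $0$.

\begin{lemma}\label{schroder}
For $k\ge1$ and $\sigma\in C^k(\overline{D^s})$,
\begin{equation}\label{LY}
\|K^n\sigma\|_{C^k}\le C\tau^{kn}\|\sigma\|_{C^k}+C|{\rm jet}_{k-1}\sigma|,
\end{equation}
where $C$ depends only on $k$, $\tau$, $D^s$ and a bound for $\|F_s\|_{C^k}$.
The spectrum of $K$ on $C^k$ in $\{|\kappa|>\tau^k\}$ consists of the products $\kappa^\alpha$ in this region, each multi-index contributing one to the algebraic multiplicity. The corresponding eigenfunctions are smooth and have nonzero $(k-1)$-jet.
\end{lemma}

\begin{proof}
If ${\rm jet}_{k-1}\sigma=0$, then $|(D^i\sigma)\circ F_s^n|\le C\tau^{(k-i)n}\|\sigma\|_{C^k}$ for $i\le k$. With \eqref{iterates} this gives $\|K^n\sigma\|_{C^k}\le C\tau^{kn}\|\sigma\|_{C^k}$. Subtracting the Taylor polynomial gives \eqref{LY} in general.
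Thus for $|\kappa|>\tau^k$ the operator $K-\kappa$ is invertible on the kernel of ${\rm jet}_{k-1}$, and ${\rm jet}_{k-1}$ identifies the generalised eigenspace in $C^k$ with the one in the space of jets.
On jets $K$ is block triangular, with eigenvalues $\kappa^\alpha$, $|\alpha|<k$.
Since $|\kappa^\alpha|\le\tau^{|\alpha|}$, the dimension of this eigenspace does not change when $k$ increases. Its elements are therefore smooth.
\end{proof}

\section{Distributions annihilated by the SRB measure}\label{sec:null}

The obstruction to a fluctuation--dissipation theorem is the closed subspace
\[
\cN_r=\{v\in\cH_r:\ \mu(Bv)=0\mbox{ for all }B\in C^\infty(M)\},\qquad r\ge d.
\]
It is invariant under multiplication by smooth functions. It is also invariant under $L_g$ for $g\in C_c^\infty(U)$, because $\mu(B\,L_gv)=\mu\big((Bg)\circ f^{-1}\cdot v\big)$.
For $r\ge j+d$, we call $v\in\cH_r$ \emph{$j$-flat} if $Pv$ has zero trace on every unstable plaque of $\Lambda$, for every differential operator $P$ of order at most $j$. In that case $\mu(Pv)=0$ for all such $P$.

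\subsection{Distributions carried by one stable manifold}

\begin{lemma}\label{oneleaf}
Take any adapted chart, $k\ge1$ and $r\ge k+d$. Let $v\in\cH_r$ have compact support in $Q\cap\{x=0\}$.
\begin{enumerate}
\item[(I)] If $P$ has order at most $k$ and $\mu(B\,Pv)=0$ for all $B\in C_c^\infty(Q)$, then $Pv$ has zero trace on every $\gamma_\omega$.
\item[(II)] Suppose that $v=\delta(x)s(y)$ for a distribution $s$. Then $s\in C^k$, and the trace of $\partial_{y_i}v$ on $\{y=0\}$ is $\partial_is(0)\,\delta$. Moreover $v\in\cN_r$ if and only if $s=0$ on $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
(I) The trace of $Pv$ on $\gamma_\omega$, multiplied by $\rho_\omega$, has order at most $N$ and is supported at $0$. It therefore has the form $\phi\mapsto\sum_{|\beta|\le N}c_\beta(\omega)\partial^\beta\phi(0)$, and the $c_\beta$ are continuous.
If they do not all vanish, choose $\beta$ of maximal length with $c_\beta\not\equiv0$. Take $B=x^\beta b(y)$ near $\supp v$. Then \eqref{disint} gives $\beta!\int c_\beta\,b\,d\nu=0$ for every smooth $b$. This is impossible, since $\nu$ has full support.

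(II) Fix $\phi\in C_c^\infty(D^u)$. By \eqref{trace} for constant graphs, $w\mapsto\int\phi(x)w(x,\cdot)\,dx$ is bounded from $\cH_r$ to $C^k$. It sends $v$ to $\phi(0)s$, which proves the first two claims.
Now put $G=\gamma_\omega-\omega$. For all $w\in\cH_r$,
\[
\int\phi(x)\big[w(x,\gamma_\omega(x))-w(x,\omega)\big]dx
=\sum_i\int_0^1\!\!\int\phi(x)\,\partial_{y_i}(G_iw)(x,\omega+tG(x))\,dx\,dt .
\]
Since $G(0)=0$ we have $G_iv=0$, so the trace of $v$ on $\gamma_\omega$ is $s(\omega)\delta$. Hence
$\mu(Bv)=\int B(0,\omega)\rho_\omega(0)s(\omega)\,d\nu(\omega)$, and the last claim follows.
\end{proof}

\subsection{Localisation at a periodic point}

We return to the chart at $p$. Define the matrices
\[
J(y)=\big[\partial_x(x\circ F)(0,y)\big]^{-1},\qquad R(x)=\partial_y(y\circ F)(x,0).
\]
Fix $\Gamma$ larger than $\|DF|_{E^u_p}\|$ and $\|DF^{-1}|_{E^s_p}\|$, and put
\begin{equation}\label{thetaj}
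\theta_j=\tfrac12\,\Gamma^{-(d+j)}.
\end{equation}
Shrinking $Q$, we may assume that $\|J\|\le1$, $\|R^{-1}\|\le\Gamma$ and $\|DF_u\|\le\Gamma$.
Choose $\chi(x,y)=\chi_u(x)\chi_s(y)$ in $C_c^\infty(Q,[0,1])$ with $F(\supp\chi)\subset Q$. We require $\chi_s=1$ near $0$, and $\chi_u=1$ near the closure of a ball $D_0$ about $0$. Let
\[
Tv=\chi\cdot v\circ F=L_\chi L^{q-1}v .
\]
This operator preserves $\cN_r$, and its essential spectral radius on $\cH_r$ tends to $0$ as $r\to\infty$.
A point whose forward $F$-orbit stays in $\supp\chi$ lies in $\{x=0\}$. A generalised eigenvector of $T$ with nonzero eigenvalue lies in the range of every $T^n$, so it is supported in $\supp\chi\cap\{x=0\}$.

\begin{lemma}\label{eigen}
Let $\theta>0$ and let $r$ be sufficiently large. If $T$ has an eigenvector $v\in\cN_r$ with eigenvalue $\lambda$, $|\lambda|\ge\theta$, then some Schr\"oder function with multiplier of modulus at least $\theta$ vanishes on $\Lambda\cap W^s(p)$.
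\end{lemma}

\begin{proof}
Choose $k\ge1$ with $\tau^k<\theta$, and $r\ge k+d$.
Since $v$ has finite order and is supported in $\{x=0\}$, there is a largest $l\ge0$ for which the tensor $x^{\otimes l}v$ is nonzero.
Its entries are annihilated by every $x_i$, so $x^{\otimes l}v=\delta(x)S(y)$ with $S\ne0$.
These entries lie in $\cN_r$. By Lemma \ref{oneleaf}(II), the entries of $S$ belong to
\[
\mathcal I=\{\sigma\in C^k(\overline{D^s}):\ \sigma=0\mbox{ on }\Omega\cap D^s\},
\]
which is a closed $K$-invariant subspace.

Multiplying the eigenvalue equation by $x^{\otimes l}$ gives
$\lambda\,x^{\otimes l}v=\chi\cdot\big[(x\circ F^{-1})^{\otimes l}v\big]\circ F$.
We have $x\circ F^{-1}(x,F_s(y))=J(y)x+O(|x|^2)$, and terms of order $l+1$ in $x$ annihilate $v$. Also $\delta(x)\circ F=|\det J(y)|\,\delta(x)$. Hence
\[
\lambda S(y)=\chi(0,y)\,|\det J(y)|\,J(y)^{\otimes l}\,S(F_s(y)).
\]
In the Euclidean norm this gives $|S(F_s(y))|\ge|\lambda||S(y)|$, and so $\|K^nS\|_\infty\ge|\lambda|^n\|S\|_\infty$.
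The spectral radius of $K$ on $\mathcal I$ is thus at least $\theta>\tau^k$.
By Lemma \ref{schroder} and the first paragraph of Section \ref{sec:recap}, $\mathcal I$ contains a smooth eigenfunction of $K$ with eigenvalue of modulus at least $\theta$.
\end{proof}

The next lemma says that transverse derivatives of order $j$ are controlled by finitely many eigenvectors of $T$. It is essential that the threshold $\theta_j$ does not depend on $r$.

\begin{lemma}\label{flat}
Let $j\ge0$ and let $r$ be sufficiently large. Suppose that for every generalised eigenvector $w\in\cN_r$ of $T$ with eigenvalue of modulus at least $\theta_j$, the traces of $\partial_y^\alpha w$, $|\alpha|\le j$, on $\{y=0\}$ vanish. Then every $v\in\cN_r$ is $j$-flat.
\end{lemma}

\begin{proof}
Take $r\ge j+d$ so large that $T$ has essential spectral radius less than $\theta_j$.
Let $\cJ_iv$ be the trace of $D_y^iv$ on $\{y=0\}$. It is a distribution with values in the linear forms on $(\mathbb R^{d_s})^{\otimes i}$.
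The hypothesis, \eqref{trace} and \eqref{remainder} give, for each fixed tensor $e$,
\begin{equation}\label{decay}
\Big|\int\chi_u\,\cJ_i(T^nw)[e]\,dx\Big|\le C\theta_j^n\|w\|\qquad(w\in\cN_r,\ i\le j).
\end{equation}

We show by induction on $i\le j$ that $\cJ_iv=0$ on $D_0$ for all $v\in\cN_r$. Assume this for all smaller orders, which is no assumption when $i=0$.
Let $b\in C_c^\infty(D_0)$. The distribution $\cJ_i(T^n(b\chi_sv))$ is supported in $F_u^{-n}(\supp b)$, and all the cutoffs equal $1$ near this set.
Expand it by the chain and Leibniz rules. All terms with fewer than $i$ derivatives of $v$ in $y$ vanish, by the induction hypothesis. After a change of variables, the remaining term gives
\begin{equation}\label{transport}
\int\chi_u\,\cJ_i\big(T^n(b\chi_sv)\big)[e]\,dx=\int b(x)\,\cJ_iv(x)[M_n(x)e]\,dx,
\end{equation}
where
\[
M_n(x)=|\det DF_u^{-n}(x)|\,\big[R(F_u^{-1}x)\cdots R(F_u^{-n}x)\big]^{\otimes i}.
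\]

Fix $\phi\in C_c^\infty(D_0)$, a tensor $e$ and a basis $(e_l)$ of tensors, and write $\phi M_n^{-1}e=\sum_lb_{n,l}e_l$.
The matrix $M_n^{-1}$ is a product of $n$ factors. Each is a fixed smooth matrix function of norm at most $\Gamma^{d+j}$, composed with an iterate of $F_u^{-1}$. By \eqref{iterates} and the Leibniz rule,
\[
\|b_{n,l}\|_{C^N}\le Cn^N\Gamma^{(d+j)n}.
\]
Apply \eqref{transport} to each pair $(b_{n,l},e_l)$ and sum over $l$. Since $b_{n,l}\chi_sv\in\cN_r$, \eqref{decay} and Proposition \ref{spaces}(I) yield
\[
\Big|\int\phi\,\cJ_iv[e]\,dx\Big|\le C\theta_j^n\,n^N\Gamma^{(d+j)n}\|v\|=Cn^N2^{-n}\|v\|.
\]
Letting $n\to\infty$ completes the induction.

Thus $Pv$ has zero trace on $D_0\times\{0\}$ for all $v\in\cN_r$ and all $P$ of order at most $j$.
Apply this to $L^{qn}v\in\cN_r$, which equals $v\circ F^n$ near $\Lambda$. We obtain the same conclusion on $F^n(D_0\times\{0\})$, and hence on every plaque in $W^u(p)$.
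By Proposition \ref{geometry}(I)--(II), every unstable plaque is a $C^\infty$ limit of such plaques. Continuity of the trace finishes the proof.
\end{proof}

\subsection{Unique continuation across the attractor}

\begin{proposition}\label{dichotomy}
The attractor is degenerate if and only if some Schr\"oder function at $p$ vanishes on $\Lambda\cap W^s(p)$. Moreover:
\begin{enumerate}
\item[(I)] If $\Lambda$ is nondegenerate, then for each $j$ and all large $r$, every element of $\cN_r$ is $j$-flat.
\item[(II)] If $\Lambda$ is degenerate, the Schr\"oder function can be chosen with $|\kappa|\ge\theta_1$. For all large $r$ there are a generalised eigenvector $w\in\cN_r$ of $T$, with eigenvalue of modulus at least $\theta_1$, and a smooth vector field $X$ such that $\mu(Xw)\ne0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that a Schr\"oder function $\sigma$ vanishes on $\Omega$. By Lemma \ref{schroder} some derivative of $\sigma$ is nonzero at $0\in\Omega$.
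So there is a largest $l$ such that all derivatives of order at most $l$ vanish on $\Omega$. The real or imaginary part of some derivative of order $l$ then has nonzero differential at a point of $\Omega$. Hence $\Lambda$ is degenerate.

If $\Lambda$ is nondegenerate there is therefore no such $\sigma$. By Lemma \ref{eigen}, for large $r$ the space $\cN_r$ contains no eigenvector of $T$ with eigenvalue of modulus at least $\theta_j$, and so no such generalised eigenvector. Lemma \ref{flat} gives (I).

Now let $\Lambda$ be degenerate. In an adapted chart at a suitable $z\in\Lambda$ there is $s\in C_c^\infty(D^s)$ that vanishes on $\Omega$ and has $ds(0)\ne0$.
By Proposition \ref{spaces}(IV) and Lemma \ref{oneleaf}(II), $\delta(x)s(y)$ belongs to $\cN_r$ and is not $1$-flat.
The hypothesis of Lemma \ref{flat} therefore fails for $j=1$. Let $w\in\cN_r$ be a generalised eigenvector for which it fails.
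By Lemma \ref{oneleaf}(I) in the chart at $p$, $w$ has zero trace on $\{y=0\}$. So some $\partial_{y_i}w$ has nonzero trace there.
The same lemma gives $B\in C_c^\infty(Q)$, which we may take real, with $\mu(B\,\partial_{y_i}w)\ne0$. Put $X=B\,\partial_{y_i}$.
Finally, the span of the iterates of $w$ contains an eigenvector with the same eigenvalue, and Lemma \ref{eigen} provides the Schr\"oder function.
\end{proof}

\section{Response functions as correlation functions}\label{sec:fdt}

We can now prove the fluctuation--dissipation theorem. The case described in the introduction is $g=1$, $P=X$. Weights of the form $g=e^{it\varphi}$ give the response of characteristic functions of Birkhoff sums.

\begin{theorem}\label{mainthm1}
Assume (A0) and (A1).
\begin{enumerate}
\item[(I)] Let $\Lambda$ be nondegenerate. Let $P$ be a differential operator with smooth coefficients, $g\in C^\infty(M)$ and $\theta>0$. There is $r$ such that for every $\epsilon>0$ some $B\in C^\infty(M)$ satisfies
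\begin{equation}\label{fdt}
\big|\mu(P\,L_g^nA)-\mu(B\,L_g^nA)\big|\le\epsilon\,\theta^n\|A\|_{C^r}
\qquad\mbox{for all $A\in C^\infty(M)$, $n\ge0$.}
\end{equation}
In particular, for every smooth vector field $X$ there is a smooth $B$ such that $\Psi_{A,X}-C_{A,B}$ is holomorphic in $\{|\zeta|<1/\theta\}$ for all $A$.
\item[(II)] Let $\Lambda$ be degenerate. There are a smooth vector field $P=X$, smooth functions $g,A$, and $\theta>0$ such that the left side of \eqref{fdt} is not $O(\theta^n)$ for any smooth $B$.
\end{enumerate}
\end{theorem}

\begin{proof}
(I) Replacing $g$ by $gg_0$ does not change \eqref{fdt}. Let $j$ be the order of $P$. Take $r$ so large that Proposition \ref{dichotomy}(I) applies and $L_g$ has essential spectral radius less than $\theta$. In $\cH_r^*$ consider
\[
\ell=\mu(P\,\cdot\,),\qquad \mathcal E=\{\mu(B\,\cdot\,):B\in C^\infty(M)\}.
\]
The annihilator of $\mathcal E$ in $\cH_r$ is $\cN_r$, and $\ell$ vanishes on $\cN_r$ by Proposition \ref{dichotomy}(I). Since $\cH_r$ is a Hilbert space, $\ell$ lies in the norm closure of $\mathcal E$.

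Let $\Pi$ be the projector of $L_g$ for the eigenvalues of modulus at least $\theta$. The space $\Pi^*\mathcal E$ is finite-dimensional, so it is closed and contains $\Pi^*\ell$.
Choose a linear right inverse $\mathcal R:\Pi^*\mathcal E\to\mathcal E$ of $\Pi^*$. For $e\in\mathcal E$ put
\[
e'=e+\mathcal R\,\Pi^*(\ell-e)\in\mathcal E.
\]
Then $(\ell-e')\circ\Pi=0$ and $\|\ell-e'\|\le C\|\ell-e\|$. By \eqref{remainder},
\[
|(\ell-e')(L_g^nA)|\le C\|\ell-e\|\,\theta^n\|A\|_{C^r},
\]
with $C$ independent of $e$. Taking $e$ close to $\ell$ proves \eqref{fdt}.

(II) Put $\theta=\theta_1/2$. Take $r$ large, and take $w$ and $X$ from Proposition \ref{dichotomy}(II). Let $\lambda$ be the eigenvalue of $w$, and let $\Pi$ now be the projector of $T$ for the eigenvalues of modulus at least $\theta$.
Choose a smooth $A$ with $\Pi A=w$. Multiplying $A$ by a cutoff equal to $1$ on $F(\supp\chi)$ changes neither $TA$ nor $\Pi A$, so we may assume that $A\in C_c^\infty(Q)$.

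Since $Q$ is small, we can choose $g$ supported in small disjoint neighbourhoods of the points $f^l(p)$, equal to $\chi$ in the neighbourhood of $p$, and equal to $1$ on $f^l(\supp\chi)$ for $0<l<q$. Then $L_g^{qn}A=T^nA$.
For any smooth $B$ we have $\mu(B\,T^nw)=0$, and therefore
\[
\mu(X\,L_g^{qn}A)-\mu(B\,L_g^{qn}A)=\mu(X\,T^nw)+O(\theta^n).
\]
The first term on the right is $\lambda^n$ times a polynomial in $n$, whose value at $0$ is $\mu(Xw)\ne0$. As $|\lambda|\ge2\theta$ and $\theta<1$, the difference is not $O(\theta^{qn})$.
\end{proof}

If $P$ and $g$ are real, we may take $B$ real by passing to real parts.
In Ruelle's decomposition $\Psi_{A,X}=\Psi^s+\Psi^u$ one has $\Psi^u=-C_{A,\,{\rm div}^uX^u}$, where ${\rm div}^uX^u$ is a H\"older function on $\Lambda$ \cite[Section 3]{Ru09}.
On a nondegenerate attractor, the stable part $\Psi^s$ is thus itself the correlation series of $A$ and $B+{\rm div}^uX^u$, up to a function holomorphic in a disc as large as we like.

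\subsection{Resonances in the power spectrum}

For real $A$ with $\mu(A)=0$, the power spectrum is $C_{A,A}(\zeta)+C_{A,A}(1/\zeta)-\mu(A^2)$. Its poles in $\{|\zeta|>1\}$ are those of $C_{A,A}$.
The next theorem shows that these generically account for all the resonances. Its first part is a form of Onsager's regression hypothesis: relaxation from a smooth initial density is reproduced by fluctuations on the attractor.

\begin{theorem}\label{mainthm2}
Assume (A0) and (A1), and let $\Lambda$ be nondegenerate.
\begin{enumerate}
\item[(I)] Let $h$ be smooth with compact support in the basin of $\Lambda$, and let $\theta>0$. There is $B\in C^\infty(M)$ such that, for every smooth $A$,
\[
\int h\cdot A\circ f^n\,d{\rm vol}=\mu(B\cdot A\circ f^n)+O(\theta^n).
\]
\item[(II)] For $A$ in a residual subset of $C^\infty(M,\mathbb R)$ and for every resonance $\lambda$, the series $C_{A,A}$ has a pole of order exactly $j(\lambda)$ at $1/\lambda$. In particular, each pole of each susceptibility is a pole of $C_{A,A}$ of at least the same order.
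\end{enumerate}
\end{theorem}

\begin{proof}
Given $\theta$, choose $j$ with $\tau^{(j+1)/2}<\theta$. Take $r\ge j+1+d$ so large that $L$ has essential spectral radius less than $\theta$ and every element of $\cN_r$ is $j$-flat.
Let $\Pi$ be the projector of $L$ for the eigenvalues of modulus at least $\theta$, and let $E$ be its range. We claim that
\begin{equation}\label{inject}
E\cap\cN_r=\{0\}.
\end{equation}
Otherwise this invariant subspace contains an eigenvector $v$, with eigenvalue $\lambda$.
Let $\psi\in C^\infty(M)$, apply Proposition \ref{geometry}(III) to $\psi g_0$, and put $\Delta_a=\gamma_a-\gamma_{\omega(a)}$.
Interpolation between $C^0$ and $C^{2N}$ gives $\|\Delta_a\|_{C^N}\le C\tau^{n/2}$. Since $v$ is $j$-flat, Taylor's formula in $y$ reduces to its remainder:
\[
\int\phi_a\,v(x,\gamma_a)\,dx=\sum_{|\alpha|=j+1}\frac{j+1}{\alpha!}\int_0^1(1-t)^j\int\phi_a\Delta_a^\alpha\,(\partial_y^\alpha v)(x,\gamma_{\omega(a)}+t\Delta_a)\,dx\,dt .
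\]
By \eqref{trace}, this is bounded by $C\|\phi_a\|_{C^N}\tau^{(j+1)n/2}$. Integrating in $a$, we get
\[
|\lambda|^n\Big|\int\psi v\,d{\rm vol}\Big|=\Big|\int\psi\,L^nv\,d{\rm vol}\Big|\le C\tau^{(j+1)n/2}.
\]
Since $|\lambda|\ge\theta$, it follows that $v=0$. This contradiction proves \eqref{inject}.

(I) By \eqref{inject}, every linear functional on the finite-dimensional space $E$ has the form $\mu(B\,\cdot\,)$.
Choose $n_0$ so that $f^{n_0}_*(h\,d{\rm vol})=h_0\,d{\rm vol}$ is supported in $f(U)$. For $n\ge n_0$,
\[
\int h\cdot A\circ f^n\,d{\rm vol}=\int h_0\,L^{n-n_0}A\,d{\rm vol}=\int h_0\,(L|_E)^{-n_0}L^n\Pi A\,d{\rm vol}+O(\theta^n).
\]
Take $B$ representing the functional $v\mapsto\int h_0\,(L|_E)^{-n_0}v\,d{\rm vol}$ on $E$, and use \eqref{remainder} once more.

(II) Fix a resonance $\lambda$, take $\theta<|\lambda|$, and let $\Pi_\lambda$ be the projector of $\lambda$. Up to a nonzero constant, the Laurent coefficient of order $j(\lambda)$ of $C_{A,B}$ at $1/\lambda$ is
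\[
b(A,B)=\mu\big(B\,(L-\lambda)^{j(\lambda)-1}\Pi_\lambda A\big).
\]
By \eqref{inject}, this continuous bilinear form is not zero. From $L(A\circ f)=L^2A$ and the invariance of $\mu$ we get
\[
b(A\circ f,B)=\lambda\,b(A,B),\qquad b(A,B\circ f)=\lambda^{-1}b(A,B).
\]
Suppose that $b(A,A)=0$ for all real $A$. Then $b$ is antisymmetric, and these identities force $\lambda^2=1$.
But $\mu$ is mixing, so $C_{A,B}-\mu(A)\mu(B)/(1-\zeta)$ has no pole on the unit circle. Hence $\lambda=1$ and $b$ is a nonzero multiple of $\mu(A)\mu(B)$, which is not antisymmetric.
So the quadratic form $b(A,A)$ is not identically zero on real $A$, and it is nonzero on an open dense set. There are countably many resonances, and the result follows.
\end{proof}

\section{Genericity of nondegenerate attractors}\label{sec:generic}

By structural stability, $f$ has an open neighbourhood $\mathcal U$ in ${\rm Diff}^\infty(M)$ such that $\Lambda_{\tilde f}=\bigcap\tilde f^n(U)$ satisfies (A1) for every $\tilde f\in\mathcal U$.

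\begin{theorem}\label{mainthm3}
The set of $\tilde f\in\mathcal U$ for which $\Lambda_{\tilde f}$ is nondegenerate is open and dense in $\mathcal U$.
\end{theorem}

\begin{proof}
It suffices to argue near an arbitrary element of $\mathcal U$, which we again call $f$.

\emph{Openness.} Let $f_i\to f$, with each $\Lambda_{f_i}$ degenerate, and let $p_i$ be the continuation of $p$.
Choose adapted charts at $p_i$ converging in $C^\infty$ to the chart at $p$. The maps $F_{s,i}$ then converge to $F_s$ in $C^\infty$ on a fixed small ball $\overline{D^s}$, on which they are $\tau$-contractions.
The number $\theta_1$ in \eqref{thetaj} can be taken independent of $i$.
Proposition \ref{dichotomy}(II) gives Schr\"oder functions $\sigma_i$ vanishing on $\Lambda_{f_i}\cap W^s(p_i)$, whose multipliers have modulus in $[\theta_1,1]$.

Fix $k$ with $\tau^{k-1}<\theta_1$, and normalise $|{\rm jet}_{k-1}\sigma_i|=1$. Use \eqref{LY} with a fixed $n$ such that $C\tau^{kn}\le\theta_1^n/2$. It shows that the $\sigma_i$ are bounded in $C^k(\overline{D^s})$.
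A subsequence converges in $C^{k-1}$ to a nonzero eigenfunction $\sigma$ of $K$, with eigenvalue of modulus at least $\theta_1$. By Lemma \ref{schroder}, $\sigma$ is smooth.
The conjugacies $\Lambda\to\Lambda_{f_i}$ tend to the identity and preserve local stable sets, so $\sigma$ vanishes on $\Omega\cap D^s$. By Proposition \ref{dichotomy}, $\Lambda$ is degenerate.

\emph{Density.} After a small perturbation of $DF(p)$, we may assume that the products $\kappa^\alpha$ are pairwise distinct.
By Lemma \ref{schroder}, each is then a simple eigenvalue of $K$. Let $\sigma_i$ now denote the Schr\"oder function with multiplier $\kappa_i$. Every Schr\"oder function is a multiple of a monomial in $\sigma_1,\dots,\sigma_{d_s}$.
By Proposition \ref{dichotomy}, it is therefore enough to produce one point of the attractor in $\{0\}\times D^s$ at which no $\sigma_i$ vanishes.
The lowest Taylor term of $\sigma_i$ must be linear, so $d\sigma_i\ne0$ near $p$, and hence on all of $W^s(p)$ by the functional equation. The zero set of $\sigma_1\cdots\sigma_{d_s}$ is thus nowhere dense.

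By Proposition \ref{geometry}(II) there is a point $z\ne p$ in $W^u(p)\cap W^s(p)$. Moving along its orbit and adjusting the radius of $D^s$, we may assume that $z\in\{0\}\times D^s$ and $z'=F^{-1}(z)\notin\{0\}\times\overline{D^s}$.
Choose a closed ball $V$ about $z'$ that contains no other point of the $f$-orbit of $z$ and is disjoint from
\[
Z=\bigcup_{0\le l<q}f^l\big(\{0\}\times\overline{D^s}\big).
\]
Pick $\tilde z\in\{0\}\times D^s$ close to $z$, at which no $\sigma_i$ vanishes. Let $\psi$ be a diffeomorphism supported in $V$ and $C^\infty$-close to the identity, with $\psi(z')=F^{-1}(\tilde z)$. Put $\tilde f=f\circ\psi$.
Then $\tilde f=f$ near $Z$, so $F_s$ and the $\sigma_i$ are unchanged on $D^s$.
The backward orbit of $z'$ is also unchanged, and $\tilde f^q(z')=\tilde z$. Hence $\tilde z$ lies in the unstable manifold of $p$ for $\tilde f$, which is contained in $\Lambda_{\tilde f}$. So $\Lambda_{\tilde f}$ is nondegenerate.
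\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Attractors that are always nondegenerate}

If $d_s=1$, a function with nonzero derivative has isolated zeros, whereas $\Omega$ has no isolated points. So $\Lambda$ is nondegenerate. This covers every attractor on a surface that satisfies (A1), such as the Plykin and derived-from-Anosov attractors.

If $\Lambda=M$, then $\Omega$ is open and $\Lambda$ is again nondegenerate.
An attractor in equilibrium has positive volume and hence equals $M$ \cite{Bo}. Its deformations through Anosov maps remain transitive, by structural stability. Theorems \ref{mainthm1}(I) and \ref{mainthm2} therefore apply along any such deformation, however dissipative the map becomes.

\subsection{A stable pole and its perturbation}

Let $G$ be a hyperbolic automorphism of $\mathbb T^2$, let $0<a<1$, and let $|t|<1-a$. On $\mathbb T^2\times[-1,1]$ consider
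\[
f_t(x,y)=(Gx,\ ay+t\cos2\pi x_1),
\]
extended to a diffeomorphism of $\mathbb T^3$. Take $A=y$ and $X=\partial_y$ near the attractor. For every $t$,
\[
\Psi_{A,X}(\zeta)=\frac1{1-a\zeta}.
\]

For $t=0$ the attractor is $\mathbb T^2\times\{0\}$, which is degenerate. Correlations of smooth functions under $G$ decay faster than any exponential, so no $C_{A,B}$ with smooth $A,B$ has a pole other than $1$. Here $1/a$ is a stable pole in Ruelle's sense, and the hypothesis of nondegeneracy cannot be dropped even when $g=1$.

For $t\ne0$ the attractor is the graph
\[
y=t\sum_{l\ge0}a^l\cos2\pi(G^{-l-1}x)_1,
\]
and $\mu$ is the lift of Lebesgue measure. The cosines in this sum are mutually orthogonal, so
\[
C_{A,A}(\zeta)=\frac{t^2}{2(1-a^2)}\cdot\frac1{1-a\zeta}.
\]
The pole now appears in the power spectrum. Its residue there is of order $t^2$, while its residue in the susceptibility does not depend on $t$. Near a degenerate attractor, a resonance can thus dominate the response and be very hard to detect in the fluctuations.

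\appendix
\section{Anisotropic Sobolev spaces near an attractor}\label{app}

We prove Proposition \ref{spaces} by following the proof of \cite[Theorem 1]{FRS}, with a cutoff.
We use the calculus of pseudodifferential operators of variable order from \cite[Section 3.2 and Appendix A]{FRS}, namely the following facts.
For a smooth real function $m$ on the cosphere bundle there is an invertible operator $\mathsf A_m$ with principal symbol $\langle\xi\rangle^{m}$.
The Hilbert space $H^m=\mathsf A_m^{-1}L^2$ lies between $H^{\max m}$ and $H^{\min m}$, contains $C^\infty$ densely, has dual $H^{-m}$, and is preserved by smooth multipliers.
Principal symbols multiply under composition and transform as functions on $T^*M$ under diffeomorphisms.
An operator of order $0$ whose principal symbol is bounded by $c>0$ for large $|\xi|$ is the sum of a compact operator and an operator of norm at most $2c$ on $L^2$.

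\subsection{The order function}

Let $\Phi(z,\xi)=(f(z),(Df_z)^{-\top}\xi)$. Over $\Lambda$ write $\xi=\xi_++\xi_-$, where $\xi_+$ annihilates $E^u$ and $\xi_-$ annihilates $E^s$.
Use the continuous adapted norm that makes this splitting orthogonal, and put $t(\xi)=|\xi_+|^2/|\xi|^2$.
The map $\Phi$ expands $\xi_+$ and contracts $\xi_-$. Hence, for a small $\beta>0$ and a suitable $\tau<1$,
\begin{align*}
|\Phi\xi|&<\tau|\xi| &&\mbox{if } t(\xi)\le\beta,\\
t(\Phi\xi)&>t(\xi) &&\mbox{if } \beta\le t(\xi)\le1-\beta,\\
|\Phi\xi|>\tau^{-1}|\xi|\ \mbox{ and }\ t(\Phi\xi)&>1-\beta &&\mbox{if } t(\xi)\ge1-\beta .
\end{align*}
These are strict inequalities on compact sets of directions. They persist over $\overline U$ if we replace the norm and the splitting by close smooth approximations and take $U$ small.

Let $m_0$ be smooth, equal to $-1$ on $[0,\beta]$, equal to $1$ on $[1-\beta,1]$, and strictly increasing in between.
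Put $m=m_0\circ t$ near $\overline U$, and extend it smoothly to the whole cosphere bundle with values in $[-1,1]$.
Then $m=1$ near the annihilator of $E^u$, and $m=-1$ near the annihilator of $E^s$.

Over $\overline U$ we have $m\circ\Phi\ge m$, and wherever equality holds we have $(|\xi|/|\Phi\xi|)^m<\tau$.
So $m\circ\Phi-m$ has a positive minimum on the compact set of directions where $(|\xi|/|\Phi\xi|)^m\ge\tau$. It follows that
\begin{equation}\label{escape}
\frac{|\xi|^{m}}{|\Phi\xi|^{m\circ\Phi}}=\Big(\frac{|\xi|}{|\Phi\xi|}\Big)^m|\Phi\xi|^{m-m\circ\Phi}\le\tau
\qquad\mbox{over $\overline U$, for large $|\xi|$.}
\end{equation}

\subsection{Proof of Proposition \ref{spaces}}

Set $\cH_r=H^{rm}$ and $\mathsf A=\mathsf A_{rm}$. Part (I) follows from the facts recalled above. The bound by a $C^N$ norm of the multiplier comes from the closed graph theorem.

For (II), write $f^*v=v\circ f$ and
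\[
\mathsf AL_g\mathsf A^{-1}=\big[\mathsf A\,g\,f^*\mathsf A^{-1}(f^*)^{-1}\big]f^*.
\]
The bracket is a pseudodifferential operator which is smoothing away from $\supp g$. Over $\overline U$ it has order $r(m-m\circ\Phi)\le0$.
By \eqref{escape}, its principal symbol is at most $2\|g\|_\infty\tau^r$ in modulus for large $|\xi|$. This proves (II) with $C_0=4\|f^*\|_{L^2\to L^2}$.

For (III), let $(\xi_x,\xi_y)$ be dual to $(x,y)$. If $\eta$ and $Q$ are small, then $m=1$ on a neighbourhood of the cone $\{|\xi_x|\le2\eta|\xi_y|\}$ over the closure of $D^u\times3D^s$.
Let $u$ be the distribution $v\mapsto\int\phi(x)(Pv)(x,\gamma(x))\,dx$. Its Fourier transform is $O(\langle\xi\rangle^k\|\phi\|_{C^0})$, so $\|u\|_{H^{-r}}\le C\|\phi\|_{C^0}$.
Outside the cone, the phase $x\cdot\xi_x+\gamma(x)\cdot\xi_y$ has gradient at least $|\xi_x|/2\ge c|\xi|$. There, integration by parts gives
\[
|\hat u(\xi)|\le C\langle\xi\rangle^{k-N}\|\phi\|_{C^N},
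\]
uniformly over $C^\infty$-bounded families of graphs.
Take $N>k+r+d$, and take a fixed operator $\mathsf E$ of order $0$ that is microlocally the identity near the cone and is microsupported in the interior of $\{m=1\}$.
Then $\|\mathsf Eu\|_{H^{-rm}}\le C\|u\|_{H^{-r}}$ and $\|(I-\mathsf E)u\|_{H^r}\le C\|\phi\|_{C^N}$. So the norm of $u$ in $H^{-rm}=\cH_r^*$ is at most $C\|\phi\|_{C^N}$, which is \eqref{trace}.

For (IV), the distribution $\delta(x)s(y)$ lies in $H^{-r}$, and its wavefront set is contained in $\{x=0,\ \xi_y=0\}$. For small $Q$ we have $m=-1$ near this set. Hence the distribution lies in $H^{rm}$. \qed

\end{document}
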